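\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\def\p{\partial}
\def\al{\alpha}
\def\be{\beta}
\def\ep{\varepsilon}
\def\om{\omega}
\def\Om{\Omega}
\def\les{\lesssim}
\def\nas{\slashed{\nabla}}
\def\Ps{\slashed{\Psi}}
\def\cP{\mathcal P}
\def\cN{\mathcal N}
\def\cE{\mathcal E}
\def\cI{\mathcal I}
\def\cJ{\mathcal J}
\def\Scal{\mathrm{Scal}}

\begin{document}
\title{Stable naked singularities for the 3D Einstein--dust system\\ without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}\medskip
Spherically symmetric dust clouds have been known since 1973 to form naked shell-crossing singularities. We prove that such singularities form for an open set of smooth asymptotically flat data for the Einstein--dust system, with no symmetry and with arbitrarily small mass. The scalar curvature blows up in finite proper time along a dust world line, while the metric stays $C^1$-close to the Minkowski metric in the region we construct. The singularity is visible from infinity, and future null infinity is incomplete. The proof applies the inverse foliation density of shock formation theory to a timelike foliation carried by the matter.

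\medskip
{\bf Keywords:} Einstein--dust system, inverse foliation density, shell crossing, naked singularity

{\bf Mathematical Subject Classification:} 35Q76, 35L72, 83C75

\tableofcontents

\section{Introduction}

We study the Einstein--dust system
\begin{equation}\label{ED}
\mathrm{Ric}-\tfrac12\Scal\,g=\rho\,U\otimes U,\qquad \nabla_UU=0,\qquad \mathrm{div}_g(\rho U)=0,
\end{equation}
where $g(U,U)=-1$ and $\rho\ge0$. Taking the trace gives $\Scal=\rho$. A \emph{datum} is a smooth quadruple $\cI=(\bar g,k,\rho_0,v_0)$ on $\mathbb R^3$ (metric, second fundamental form, density and velocity) which solves the constraints
\begin{equation}\label{con}
\Scal(\bar g)-|k|^2+(\mathrm{tr}\,k)^2=2\varrho,\qquad \mathrm{div}\,k-d\,\mathrm{tr}\,k=J,
\end{equation}
with $\varrho=\rho_0/(1-|v_0|_{\bar g}^2)$ and $J=\varrho\,\bar g(v_0,\cdot)$. Write $r=|x|$ and $\om=x/r$. We require that $\rho_0=0$ for $r\ge7/2$, and that $\bar g_{ij}=(1+\chi M/r)\delta_{ij}+\bar h_{ij}$ with $\bar h\to0$ at infinity. Here $\chi(r)$ is a fixed cutoff, equal to $0$ near $0$ and to $1$ for $r\ge1$. The distance between two data is obtained by applying the norm
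\begin{equation}\label{norm}
|M|+\sum_{|I|\le N+5}\big\|\langle r\rangle^{1+|I|}\nabla^I(\nabla\bar h,k)\big\|_{L^2}+\|(\rho_0,v_0)\|_{C^{N+5}}
\end{equation}
to their difference.

Fix $V\in C_0^\infty(-1,1)$ with $|V'|\le1$, $V(0)=0$ and $V'(0)=-1$. For $0<\ell\le1/100$ put
\begin{equation}\label{vbar}
\bar v(r)=\ell\,V\Big(\frac{r-3}{\ell}\Big).
\end{equation}
This is a short pulse of width $\ell$ and slope of order one. Appendix \ref{A} gives spherically symmetric data $\cI_\ep$ with $v_0=\bar v\p_r$ and with $(M,\bar h,k,\rho_0)$ of size $O(\ep)$. They satisfy $M>0$, and $\rho_0\sim\ep$ for $r\le13/4$.

Following Christodoulou \cite{C99b}, we test null infinity as follows. Let $C_4$ be the outgoing null hypersurface issuing from the initial sphere $\{r=4\}$. Consider the ingoing null geodesics normal to the initial sphere $\{r=r_0\}$, normalized to have unit energy there. Future null infinity is \emph{incomplete} if there is a constant $C$ with this property: for every large $r_0$, one of these geodesics, maximally extended, has affine length at most $C$ to the future of $C_4$.

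\begin{theorem}\label{main}
There are $N\in\mathbb N$ and $\ell,\ep_0>0$ with the following property. For each $0<\ep\le\ep_0$ there is $\delta>0$ such that the maximal globally hyperbolic development of every datum within distance $\delta$ of $\cI_\ep$ contains a region $\cE=\{t\ge0,\ r>\zeta(t,\om)\}$, covered by wave coordinates, for which:
\begin{itemize}
\item[(1)] $|g-\eta|+|\p g|\les\ep$ in $\cE$, where $\eta$ is the Minkowski metric.
\item[(2)] There is a dust world line $\gamma:[0,t_*)\to\cE$, with $t_*<2$, such that
\[
\Scal(\gamma(t))=\rho(\gamma(t))\sim\frac{\ep}{t_*-t}.
\]
\item[(3)] For $t\ge2$ the metric is $C^2$ up to $\{r=\zeta\}$. This hypersurface is null, and $\zeta=t-M\ln t+O(1)$. It has a generator $\Lambda$, defined for all $t\ge2$, such that every future causal curve in $\cE$ tending to a point of $\Lambda$ has all of $\gamma$ in its past. Such a curve has no future endpoint in the maximal development.
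\item[(4)] Future null infinity is incomplete.
\end{itemize}
\end{theorem}

\begin{remark}
Naked shell crossings were found in spherical symmetry by Yodzis, Seifert and M\"uller zum Hagen \cite{YSM}. Christodoulou \cite{C84} proved that naked central singularities occur in the same class, and Joshi and Kr\'olak \cite{JK} treated the quasi-spherical Szekeres metrics. In these families \eqref{ED} reduces to ordinary differential equations, and there are no gravitational waves. Naked shell crossings have long been expected to survive general perturbations. To our knowledge, Theorem \ref{main} is the first proof.
\end{remark}

\begin{remark}
Naked singularities have also been constructed for a scalar field \cite{C94}, for a fluid with pressure \cite{GHJ} and in vacuum \cite{RS}. These constructions rest on self-similarity and do not give open sets of data, and those of \cite{C94} are unstable \cite{C99a}. Our theorem shows that for dust no genericity assumption can rescue weak cosmic censorship. It says nothing against the conjecture in vacuum or for collisionless matter. We do not describe the whole boundary of the maximal development.
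\end{remark}

\begin{remark}
For compressible fluids on a fixed background, the boundary of the maximal development near a shock is studied in \cite{C07,SV,AS}. Speck \cite{Sp1,Sp2} proved blow-up for systems with several speeds when the singular family is the fastest. Here it is the slowest: gravitational waves cross the collapsing shells in both directions and also glide along them. J. Anderson and J. Luk have announced in lectures a shock formation result for the Einstein--Euler system with pressure. That mechanism is a different one, in which sound cones focus and the density stays bounded.
\end{remark}

Let us describe the proof. Its starting point is the method by which Lu and Yin \cite{LY}, following Christodoulou \cite{C07} and Miao and Yu \cite{MY}, prove shock formation for short pulses. The solution is kept regular in coordinates adapted to a foliation, while a transport equation drives the inverse foliation density $\mu$ to zero. The top order energies may degenerate, and a descent removes the degeneration at lower orders. We use the foliation by dust shells $\{a=\mathrm{const}\}$, where $a$ is the initial radius of a particle. Then
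\[
\mu=(\p_ra)^{-1}=1+t\bar v'(a)+O(\ep),\qquad \rho\sim\rho_0/\mu .
\]
Three further points are needed.

$\bullet$ Commuting $j$ times with the flow produces an error of size $j/\mu$. Handled directly, this makes the degeneration grow with the number of derivatives, and the descent fails. A Rellich--Morawetz multiplier across the pulse reduces every $j$ to $j\le1$, so that one fixed weight serves at all orders.

$\bullet$ The density loses a derivative. As in \cite{FB}, the loss disappears after one differentiation along the flow. For purely angular derivatives we use Alinhac's good unknown \cite{Al}, and remove the remaining divergence by an algebraic correction.

$\bullet$ To reach null infinity, we replace the uncontrolled interior at time $t=2$ by a regular cloud of collisionless matter with exactly the same exterior field. The stability theorem of Lindblad and Taylor \cite{LT} then applies.

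Section \ref{S2} contains the equations and the quoted results. Section \ref{S3} states the bootstrap assumptions. Sections \ref{S4} and \ref{S5} prove the linear and the higher order estimates. Section \ref{S6} produces the singularity, and Section \ref{S7} shows that it is naked.

We use these conventions.
\begin{itemize}
\item Greek indices run over $0,\dots,3$ and Latin ones over $1,2,3$. Components and the derivatives $\p_\al$ are Cartesian.
\item The parameters are chosen in the order $A$, $N$, $\ell$, $\ep$, $\delta$. Here $A$ is a large absolute integer, $s=A+40$, $N=2s-2$ and $\ell\le1/A$.
\item $C_0$, $c_0$ and the constants in $O(\ell)$ are absolute. $C_N$ depends only on $A$ and $N$. The constants in $\les$ and $\sim$ may also depend on $\ell$, but not on $\ep$.
\end{itemize}

\section{Some preliminaries}\label{S2}

Write $g=\eta+h$ and $U=U^0D$, where $D=v^\al\p_\al$ and $v^0=1$. Put $n=\sqrt{|\det g|}\,\rho U^0$. Under the wave coordinate condition
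\begin{equation}\label{gauge}
g^{\al\be}\p_\al g_{\be\kappa}=\tfrac12g^{\al\be}\p_\kappa g_{\al\be},
\end{equation}
the system \eqref{ED} becomes
\begin{equation}\label{red}
g^{\al\be}\p^2_{\al\be}h=F:=Q+nS(h,v),\qquad Dv=B(h,v)\p h,\qquad \p_\al(nv^\al)=0 .
\end{equation}
Here $Q=Q(h)(\p h,\p h)$ is quadratic in $\p h$, and all coefficients are smooth. At $t=0$ we take $g_{ij}=\bar g_{ij}$, $g_{00}=-1+\chi M/r$, $g_{0i}=0$ and $v=|g_{00}|^{1/2}v_0$. Then $k$ and \eqref{gauge} determine $\p_tg$.

We use the classical local theory \cite{FB,CB}. Smooth data for \eqref{red}, with $h$ small and $|v|\le1/2$, have a smooth solution for a time depending only on their $C^{10}$ norm. Solutions are unique in domains of dependence of $g$, and are stable under perturbation of the data on compact regions. The constraints imply that \eqref{gauge} propagates. A development of an open subset of the data embeds in the maximal development \cite{CG}. Where $n=0$, the field $v$ is only an auxiliary geodesic field.

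We also use the following consequence of the main theorem of \cite{LT}, taken with eleven derivatives, weight exponent $1/2$ and initial time $2$. It is a result in finite Sobolev norms.

\begin{theorem}[Lindblad--Taylor]\label{LT}
Let $(g,\p_tg,f)$ be data on $\{t=2\}\times\mathbb R^3$ for the massive Einstein--Vlasov system which satisfy the constraints and \eqref{gauge}. Let $f\ge0$ be supported in a fixed compact subset of phase space. Suppose that $M\ge0$, that $h^1_{\al\be}=h_{\al\be}-\chi\frac Mr\delta_{\al\be}$ tends to zero at infinity, and that
\[
M+\sum_{|I|\le11}\|\langle r\rangle^{1+|I|}\p\p^Ih^1\|_{L^2}+\|f\|_{H^{11}}\le\ep' .
\]
If $\ep'$ is small, the solution exists for all $t\ge2$ and satisfies \eqref{gauge}. Moreover
\begin{equation}\label{decay}
|\Gamma^Ih^1|\le C\ep' r^{-19/20}\langle r-t\rangle^{-1/2}\qquad\text{for }|I|\le4,\ r\ge t-\ln t,
\end{equation}
where $\Gamma$ ranges over translations, rotations, boosts and the scaling field.
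\end{theorem}

Define $a$ and $\theta\in\mathbb S^2$ by $Da=D\theta=0$, with $(a,\theta)=(r,\om)$ at $t=0$. While $\p_ra>0$ we use the coordinates $y=(t,a,\om)$, in which $r=\phi(y)$. The \emph{inverse foliation density} is
\[
\mu=\p_a\phi .
\]
Let $T$ be the time derivative at fixed $(a,\om)$. Let $R_i$ be the rotations and $\nas$ the gradient on $\mathbb S^2$, at fixed $(t,a)$. The letter $Z$ denotes any of $T,\p_a,R_1,R_2,R_3$. The chain rule gives
\begin{equation}\label{chain}
\begin{gathered}
\p_\al=\mathring\p_\al+\nu_\al\p_r,\qquad \mu\p_r=\p_a,\qquad \nu_\al=\mu\p_\al a=\p_\al r-\mathring\p_\al\phi,\\
\mathring\p_0=T,\qquad \mathring\p_i=\phi^{-1}\nas_i,\qquad D=T+\phi^{-1}v^i\nas_i,\qquad dx\,dt=\mu r^2\,dy,
\end{gathered}
\end{equation}
where $dy=dt\,da\,d\om$. With $n_0=n|_{t=0}$, conservation of mass reads
\begin{equation}\label{mass}
\mu n=a^2\phi^{-2}\,n_0(a\theta)\det(\p\theta/\p\om).
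\end{equation}

The \emph{background} is the free flow in Minkowski space: $h=0$, $n=0$, $v=\bar v(a)\om$, $\theta=\om$ and $\phi=\bar\phi:=a+t\bar v(a)$. Our unknowns are
\[
\Xi=\big(\phi-\bar\phi,\ \theta-\om,\ v-\bar v(a)\om,\ h\big),\qquad W_\al=\p_\al h .
\]
Since $D\phi=v\cdot\om$ and $Dh=v^\al W_\al$, we have
\begin{equation}\label{tr}
D\Xi=\mathcal F(y,\Xi,W),\qquad \mathcal F\text{ smooth},\quad \mathcal F(y,0,0)=0 .
\end{equation}
For a one-form $\Psi$ put
\[
\cP\Psi=\mu\big(g^{\al\be}\p_\al\Psi_\be,\ \p_\al\Psi_\be-\p_\be\Psi_\al\big),\qquad
\cP_D\Psi=\mu\big(g^{\al\be}\p_\al\Psi_\be,\ v^\al(\p_\al\Psi_\be-\p_\be\Psi_\al)\big).
\]
Regarding $W$ as a collection of one-forms, one for each component of $h$, we get
\begin{equation}\label{PW}
\cP W=(\mu F,0).
\end{equation}
By \eqref{chain}, $\cP$ is a first order operator in the fields $Z$ whose coefficients are smooth functions of $(y,\Xi,Z\phi)$. By \eqref{mass}, $\mu F$ is a smooth function of $(y,\Xi,Z\Xi,W)$. Thus no negative power of $\mu$ occurs in \eqref{tr} or \eqref{PW}.

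Finally, let $u=r-t+z$ be the outgoing optical function, with $g^{\al\be}\p_\al u\p_\be u=0$ and $z|_{t=0}=0$. Its level sets are denoted by $C_u$.

\section{Bootstrap assumptions and the behavior of $\mu$}\label{S3}

For $\frac12\le t_1\le2$ and $\frac32\le u_1\le\frac52$ set
\[
\tau=\min\{t_1-t,\ u-u_1,\ 10-t-r/2\},\qquad \Om=\Om^{t_1,u_1}=\{t\ge0,\ \tau\ge0\}.
\]
Assume that the solution and $u$ are smooth on the compact set $\Om$, that $\mu>0$ there, and that
\begin{equation}\label{BA}
\|(\Xi,W,z)\|_{C^s(\Om)}+\|\p_rz\|_{L^\infty(\Om)}\le\ep^{1/2}.
\end{equation}
Norms on $\Om$ refer to the coordinates $y$. No constant below depends on $t_1$, $u_1$ or $\min\mu$. We take $\delta\le\ep$. Then $\|n_0\|_{C^{N+1}}\les\ep$, and the equations give
\begin{equation}\label{init}
|Z^I(\Xi,W,z)|\les\ep\quad\text{at }t=0,\qquad |I|\le N .
\end{equation}

\begin{lemma}\label{L31}
In $\Om$ the following hold.
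\begin{itemize}
\item[(1)] $1\le r\le20$, $\mu\le4$, $\mu|\p v|\le C_0$, $v=O(\ell)$, $\nu=dr+O(\ell)$ and $du=dr-dt+O(\ell)$.
\item[(2)] Almost everywhere, the $g$-gradient of $\tau$ is future causal, and $T\tau$ and $D\tau$ equal $-1+O(\ell)$.
\item[(3)] $|\mu-1-t\bar v'|+|T\mu-\bar v'|+|D\mu-\bar v'|\les\ep^{1/2}$. Moreover $\mu\ge\frac12$ for $|a-3|\ge\ell$, and
\begin{equation}\label{mutau}
\mu\ge\tau/6 .
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
All statements except \eqref{mutau} follow from \eqref{BA}, \eqref{chain}, $|\bar v|\le\ell$ and $|\bar v'|\le1$. Since $\tau\le2$, it suffices to prove \eqref{mutau} at a point where $\mu\le\frac12$. As $t\le2$, we then have $T\mu\le-\frac15$ on the whole integral curve of $T$ through this point. The curve stays in $\Om$ for a further time at least $5\tau/6$, and $\mu$ is positive at its end.
\end{proof}

By (2), $\Om$ lies between $\{t=0\}$ and a Lipschitz graph over $\{u_1\le a\le20\}$. The height of the graph is comparable to $\min\{1,a-u_1,20-a\}$. Hence Sobolev embedding and extension hold on $\Om$ with uniform constants.

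Define
\[
\|f\|^2=\int_\Om\varpi|f|^2\,dy,\qquad \varpi=\tau^{2A}e^{-t/\ell},\qquad \cN_m=\sum_{|I|\le m}\|Z^I(\Xi,W)\| .
\]
Put $\cN_{-1}=0$, and let $[f]$ be the $L^2$ norm of $f$ on $\Om\cap\{t=0\}$.

\begin{lemma}\label{L32}
For $1\le b\le A$,
\begin{equation}\label{hardy}
\|\tau^{b-1}f\|_{L^2(\Om)}\les\|\tau^bDf\|_{L^2(\Om)}+[f].
\end{equation}
For $|I|\le m\le N$,
\begin{equation}\label{Xi}
\|Z^I\Xi\|+\|\mu^{-1}Z^I\Xi\|+\|DZ^I\Xi\|\les\ep+\sum_{|I'|\le m}\|Z^{I'}W\| .
\end{equation}
\end{lemma}
\begin{proof}
For \eqref{hardy}, integrate $D(\tau^{2b-1}f^2)$ over $\Om$. Use $D\tau\le-\frac12$, the smallness of the divergence of $D$ with respect to $dy$, and the Cauchy--Schwarz inequality.

When \eqref{tr} is differentiated $m$ times, at most one factor in each product has order above $s$. Therefore $|DZ^I\Xi|\les\sum_{|I'|\le m}|Z^{I'}(\Xi,W)|$. Pair $DZ^I\Xi$ with $\tau^{2A}e^{-Kt}Z^I\Xi$ for a large $K$, integrate, and sum over $I$. This bounds the first and third terms in \eqref{Xi}. The second is then bounded by \eqref{mutau} and \eqref{hardy}.
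\end{proof}

\section{Energy estimates for the linearized equations}\label{S4}

For a one-form $\Psi$, let $\Psi_r=\om^i\Psi_i$ and $\Ps_i=\Psi_i-\om_i\Psi_r$. Let $\Psi^\sharp=(\Psi_0+\Psi_r,\Ps)$ be its components tangent to the flat outgoing cones.

\begin{proposition}\label{P41}
For every smooth one-form $\Psi$ on $\Om$,
\begin{align}
\|\Psi^\sharp\|&\le C_0A^{-1/2}\big(\|\Psi\|+\|\cP_D\Psi\|\big)+C_N[\Psi],\label{E}\\
\|\Psi\|&\le C_0\|\Ps\|+C_0\ell\|\cP\Psi\|+C_N[\Psi].\label{Mor}
\end{align}
\end{proposition}
\begin{proof}
Raise indices with $g$. For a bounded future timelike field $X$ put
\[
\mathbb T^\al_\be=\Psi^\al\Psi_\be-\tfrac12\delta^\al_\be\Psi^\kappa\Psi_\kappa,\qquad \cJ^\al=\mathbb T^\al_\be X^\be .
\]
Then
\[
\p_\al\cJ^\al=(g^{\al\be}\p_\al\Psi_\be)\Psi_\kappa X^\kappa+\Psi^\al X^\be(\p_\al\Psi_\be-\p_\be\Psi_\al)+\mathbb T^\al_\be\p_\al X^\be+O(|W||\Psi|^2).
\]
The weight $\varpi$ vanishes on the future boundary of $\Om$. The divergence theorem gives
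\begin{equation}\label{id}
\int_\Om\varpi\Big(-\frac\mu\ell\cJ^0+2A\frac\mu\tau\cJ^\al\p_\al\tau+\mu\p_\al\cJ^\al\Big)r^2dy=-\int_{\Om\cap\{t=0\}}\varpi\cJ^0dx .
\end{equation}
For both multipliers below, $-\cJ^0\ge c_0|\Psi|^2$. Also $\cJ^\al\p_\al\tau\ge0$, by the dominant energy property of $\mathbb T$ and Lemma \ref{L31}(2).

\medskip
\textbf{Part 1. The multiplier $X=D$}

In Minkowski space with $X=\p_t$ one has $\cJ^\al\p_\al(r-t)=\frac12|\Psi^\sharp|^2$. The other two functions defining $\tau$ have uniformly timelike gradients. Lemma \ref{L31}(1) therefore gives $\cJ^\al\p_\al\tau\ge c_0|\Psi^\sharp|^2-C_0\ell|\Psi|^2$. Since $\cJ^\al\p_\al\tau\ge0$, we may first replace $\mu/\tau$ by $1/6$ in \eqref{id}, and then insert this lower bound. Using $A\ell\le1$ and $\mu|\p v|\le C_0$, we find
\[
A\|\Psi^\sharp\|^2\le C_0\|\Psi\|\big(\|\Psi\|+\|\cP_D\Psi\|\big)+C_N[\Psi]^2 .
\]
This proves \eqref{E}.

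\medskip
\textbf{Part 2. The multiplier $X=\p_t+q(a)\p_r$}

Take $q(a)=\frac12\tanh\frac{a-3}\ell$. Then $0<q'\le1/\ell$, and $q'+\mu/\ell\ge c_0/\ell$ by Lemma \ref{L31}(3). Since $\mu\p_\al q=q'\nu_\al$,
\[
\Big|\mu\,\mathbb T^\al_\be\p_\al X^\be-\tfrac12q'\big(\Psi_0^2+\Psi_r^2-|\Ps|^2\big)\Big|\le C_0|\Psi|^2 .
\]
Dropping the second term in \eqref{id}, we obtain
\[
\frac{c_0}\ell\|\Psi\|^2\le\frac{C_0}\ell\|\Ps\|^2+C_0\|\Psi\|\big(\|\Psi\|+\|\cP\Psi\|\big)+C_N[\Psi]^2 .
\]
For small $\ell$ this gives \eqref{Mor}.
\end{proof}

Estimate \eqref{E} uses only the contraction of $d\Psi$ with $D$. This allows us to remove a spatial divergence from the source.

\begin{lemma}\label{L41}
Let $P=P^i\p_i$ and $\lambda=-g(P,D)/g(D,D)$. Let $Y$ be the one-form $g$-dual to $P+\lambda D$. Then
\[
|Y|+\big|\cP_DY-(\mu\p_iP^i,0)\big|\les|P|+|D(\mu P)| .
\]
\end{lemma}
\begin{proof}
We have $v^\al Y_\al=0$. Hence
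\begin{align*}
g^{\al\be}\p_\al Y_\be&=\p_iP^i+D\lambda+\lambda\p_iv^i+O(|W||Y|),\\
v^\al(\p_\al Y_\be-\p_\be Y_\al)&=DY_\be+Y_\al\p_\be v^\al .
\end{align*}
Multiply by $\mu$, and use that $\mu\p v$, $D\mu$, $Dv$ and $Dg$ are bounded.
\end{proof}

\section{$L^2$ estimates of higher order derivatives}\label{S5}

\begin{proposition}\label{P51}
If $A$ is large, $\ell$ is small in terms of $N$, and $\ep$ is small in terms of $\ell$, then $\cN_N\les\ep$.
\end{proposition}
\begin{proof}
Put $e_m=\ep+\ep^{1/2}\cN_N+\cN_{m-1}$. It suffices to show that $\cN_m\les e_m$ for $0\le m\le N$. Induction then gives $\cN_N\les\ep+\ep^{1/2}\cN_N$, and the last term can be absorbed.

Fix $m$, and write $f\simeq f'$ if $\|f-f'\|\les e_m$. When \eqref{PW} is differentiated at most $N$ times, at most one factor in each product has order above $N/2+1=s$. Consider a product in which all derivatives of $(\Xi,W)$ have order at most $N$. By \eqref{BA}, it is $\simeq0$ in each of these cases:
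\begin{itemize}
\item it contains two factors of the form $Z^I(\Xi,W)$;
\item it contains $n_0$ or one of its derivatives;
\item it contains a factor $Z^I(\Xi,W)$, and all such factors have order at most $m-1$.
\end{itemize}

Let $\hat R_i$ be $R_i$ plus the constant matrix by which the rotation acts on form indices. These operators commute with the background operator $\bar\cP$, which is rotation invariant. For $0\le j\le m$ set
\[
\Psi^{j,I}=D^j\hat R^IW\simeq T^jR^IW,\qquad I\in\{1,2,3\}^{m-j}.
\]
Let $\Psi^j=(\Psi^{j,I})_I$, with the $\ell^2$ norm in $I$. Put $X_j=\|\Psi^j\|$ and $\Sigma=\sum_jX_j$.

\medskip
\textbf{Part 1. At least one derivative along the flow}

Let $j\ge1$, and apply $D^j\hat R^I$ to \eqref{PW}. Apart from $\cP\Psi^{j,I}$, the only factors of order $m+1$ are $D^jR^IZ\Xi$. Move one $D$ to the right and use \eqref{tr}. This lowers their order to $m$. They are multiplied by $ZW$, $W$ or $n_0$, so these terms are $\simeq0$. Only the background commutator remains:
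\[
\cP\Psi^{j,I}\simeq-j\,(T\bar\cP)\,T^{j-1}\hat R^IW .
\]
Here $T\bar\cP$ is obtained by differentiating the coefficients of $\bar\cP$. On the background $\nu=(-\bar v,\om)$ is independent of $t$, so $T\bar\cP$ contains no $\p_a$. Its coefficients are controlled by $T\p_a\bar\phi$ and $T(\p_a\bar\phi/\bar\phi)$, which are bounded by $C_0$. Thus
\begin{equation}\label{comm}
\|\cP\Psi^j\|\le C_0\,j\,(X_j+X_{j-1})+Ce_m .
\end{equation}

Next, evaluating $dW=0$ on $(T,R_i)$ gives $(R_ix^\al)TW_\al=(Tx^\al)R_iW_\al$. Applying $T^{j-1}R^I$, we get
\[
\bar\phi\,(R_i\om)\cdot\Ps^{j,I}\simeq\Psi^{j-1,iI}_0+\bar v\,\Psi^{j-1,iI}_r .
\]
Now $\sum_i|(R_i\om)\cdot\Ps|^2=|\Ps|^2$. Also $|\Psi|\le C_0(|\Psi^\sharp|+|\Psi_0+\bar v\Psi_r|)$. Therefore
\begin{equation}\label{swap}
\|\Ps^j\|\le C_0X_{j-1}+Ce_m,\qquad X_0\le C_0\big(\|(\Psi^0)^\sharp\|+\|\Ps^1\|\big)+Ce_m .
\end{equation}
The constants $C_0$ in \eqref{comm} and \eqref{swap} do not depend on $m$.

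\medskip
\textbf{Part 2. Purely angular derivatives}

Let $|I|=m\ge1$, $\dot\phi=R^I(\phi-\bar\phi)$ and $\dot\theta=R^I(\theta-\om)$. Apply $\hat R^I$ to \eqref{PW}. By \eqref{chain}, the terms of order $m+1$ arising from the coefficients of $\mu\p_\al W$ are
\[
\p_a\dot\phi\,\mathring\p_\al W-\mathring\p_\al\dot\phi\,\p_aW=\mu\big(\p_r\dot\phi\,\p_\al W-\p_\al\dot\phi\,\p_rW\big).
\]
Their contribution to $\hat R^I\cP W$ is exactly
\[
\big(\p_a(\dot\phi F),0\big)-\cP(\dot\phi\,\p_rW)+\dot\phi\,\mu\,[\mu^{-1}\cP,\p_r]W .
\]
The commutator is a Cartesian first order operator with bounded coefficients. The last term is thus bounded by $C|\dot\phi||ZW|$, and is $\simeq0$.

On the right-hand side, $R^I(\mu Q)\simeq\p_a(\dot\phi Q)$. By \eqref{mass}, $R^I(\mu nS)\simeq\sum_iR_ip_i$, where $p_i$ is linear in $\dot\theta$ with coefficients of size $O(\ep)$ in $C^1(\Om)$. Hence
\[
\cP\big(\Psi^{0,I}-\dot\phi\,\p_rW\big)\simeq\Big(\sum_iR_ip_i-\p_a(\dot\phi\,nS),\ 0\Big).
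\]
Consider the spatial vector field $P=\mu^{-1}\sum_ip_iR_i-\dot\phi\,nS\,\p_r$. Since $dx=\mu r^2da\,d\om$,
\[
\mu\p_iP^i=r^{-2}\Big(\sum_iR_i(r^2p_i)-\p_a(r^2\dot\phi\,nS)\Big)\simeq\sum_iR_ip_i-\p_a(\dot\phi\,nS).
\]
In the last step we used $n\p_ar=\mu n=O(\ep)$. The Cartesian components of $\mu P$ are linear in $R^I\Xi$, with coefficients of size $O(\ep)$ in $C^1(\Om)$. So \eqref{Xi} gives $P\simeq0$ and $D(\mu P)\simeq0$. It also gives $\dot\phi\,\p_rW=\mu^{-1}\dot\phi\,\p_aW\simeq0$.

Take $Y$ from Lemma \ref{L41}, and put $\widetilde\Psi=\Psi^{0,I}-\dot\phi\,\p_rW-Y$. Then $\widetilde\Psi\simeq\Psi^{0,I}$, $\cP_D\widetilde\Psi\simeq0$ and $[\widetilde\Psi]\les\ep$. Estimate \eqref{E} yields
\begin{equation}\label{ang}
\|(\Psi^0)^\sharp\|\le C_0A^{-1/2}X_0+Ce_m .
\end{equation}

\medskip
\textbf{Part 3. Choice of $A$ and $\ell$}

Let $m\ge1$. By \eqref{Mor} and \eqref{comm},
\begin{equation}\label{Xj}
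X_j\le C_0\|\Ps^j\|+C_N\ell\,\Sigma+Ce_m\qquad(j\ge1).
\end{equation}
Add the case $j=1$ to the second inequality in \eqref{swap}. Then use \eqref{ang}, and \eqref{E} with \eqref{comm} for $j=1$. The result is
\[
X_0+X_1\le C_0A^{-1/2}(X_0+X_1)+C_N\ell\,\Sigma+Ce_m .
\]
Fix $A$ so large that $C_0A^{-1/2}\le\frac12$. This fixes $s$ and $N$. For $j\ge2$, \eqref{Xj} and \eqref{swap} give $X_j\le C_0X_{j-1}+C_N\ell\Sigma+Ce_m$. Hence $\Sigma\le C_N\ell\Sigma+Ce_m$. Fix $\ell$ so small that $C_N\ell\le\frac12$. Then $\Sigma\les e_m$.

For $m=0$ we have $\cP W\simeq0$. So \eqref{E} and \eqref{Mor} give $X_0\le C_0A^{-1/2}X_0+Ce_0$, with the same conclusion.

\medskip
\textbf{Part 4. Transversal derivatives}

The coefficient of $\p_a$ in $\cP$ is the map $\Psi\mapsto(\nu^\al\Psi_\al,\nu\wedge\Psi)$. It has a smooth left inverse, because $\nu^\al\nu_\al=1+O(\ell)$. Thus \eqref{PW} expresses $\p_aW$ linearly in $TW$, $R_iW$ and $\mu F$, with coefficients smooth in $(y,\Xi,Z\Xi)$. Differentiate $m-1$ times, and use induction on the number of $\p_a$. This gives $\|Z^IW\|\les\Sigma+e_m\les e_m$ for $|I|\le m$. By \eqref{Xi}, $\cN_m\les e_m$.
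\end{proof}

\section{Singularity formation}\label{S6}

\subsection{Descent scheme}

\begin{proposition}\label{P61}
Under \eqref{BA},
\[
\|(\Xi,W)\|_{C^{s+1}(\Om)}+\|z\|_{C^s(\Om)}+\|\p_rz\|_{L^\infty(\Om)}\les\ep .
\]
\end{proposition}
\begin{proof}
Each use of \eqref{hardy} trades one derivative for one power of $\tau$. After $A$ steps, Proposition \ref{P51} and \eqref{init} give $\|(\Xi,W)\|_{H^{N-A}(\Om)}\les\ep$. Since $N-A-3\ge s+1$, Sobolev embedding bounds the first term.

Insert $\p_\al u=\p_\al(r-t)+\mathring\p_\al z+\nu_\al\p_rz$ into the eikonal equation. On the background, its derivative with respect to $\p_rz$ is $2(1-\bar v)\ne0$. By the implicit function theorem,
\begin{equation}\label{eik}
\p_rz=\mathcal H(y,\Xi,Z\Xi,Tz,Rz),\qquad\text{that is,}\qquad \p_az=\mu\mathcal H .
\end{equation}
The function $\mathcal H$ is smooth, and vanishes when $h$, $Tz$ and $Rz$ do. The characteristic field of \eqref{eik} is
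\[
\mathcal X=\p_a-\mu\frac{\p\mathcal H}{\p(Tz)}T-\mu\sum_i\frac{\p\mathcal H}{\p(R_iz)}R_i .
\]
Its integral curves are the null generators of the $C_u$, parametrized by $a$. Followed backwards, they stay in $\Om$ and reach $t=0$ within parameter length $20$. Differentiating \eqref{eik} and using \eqref{BA}, we obtain
\[
|\mathcal XZ^Iz|\les\ep+\sum_{|I'|\le s}|Z^{I'}z|,\qquad |I|\le s .
\]
Gronwall's inequality and \eqref{init} bound $z$. Then \eqref{eik} bounds $\p_rz$.
\end{proof}

\subsection{The singular point}\label{S62}

Fix $u_1$. For $t\le\frac12$ the background has $\mu\ge\frac12$. By local stability, the assumptions of Section \ref{S3} hold with $t_1=\frac12$. We increase $t_1$, and Proposition \ref{P61} improves \eqref{BA} throughout.

While $\mu$ has a positive lower bound, \eqref{chain} converts these bounds into Cartesian ones. We can then extend the Cauchy data across the edges of the top slice, and solve \eqref{red} and the eikonal equation for a uniform further time. The part of the result lying in $\Om$ does not depend on the extension, by Lemma \ref{L31}(2). Hence there are two cases. Either the assumptions of Section \ref{S3} hold with $t_1=2$, and we call $u_1$ \emph{good}. Or $\min_\Om\mu\to0$ as $t_1$ increases to some limit.

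By restriction, numbers larger than a good one are good. If $u_1\ge2.1$, then $t\le0.95$ wherever $|a-3|\le\ell$, so $u_1$ is good by Lemma \ref{L31}(3). If some $u_1\le1.9$ were good, its domain would contain points with $a=3$ and $t=1.05$, where $\mu<0$. Thus the infimum $u_*$ of the good numbers lies in $[1.9,2.1]$. Put
\[
\Om_*=\bigcup_{u_1>u_*}\Om^{2,u_1}.
\]
In the coordinates $y$, the functions $\Xi,W,z$ extend to $C^{s-1}$ functions on $\overline{\Om_*}$.

We claim that $\inf_{\Om_*}\mu=0$. For $u_1$ slightly below $u_*$, the domains $\Om^{t_1,u_1}$ contain points with arbitrarily small $\mu$. These points have $t\ge0.9$. Moving backwards along $T$ for the time $2(u_*-u_1)$ brings them into $\Om_*$, where the two solutions agree by uniqueness. Since $|T\mu|\le2$, we get $\inf_{\Om_*}\mu\le4(u_*-u_1)$. The claim follows.

So $\mu=0$ at some point $p_*=(t_*,a_*,\om_*)$ of $\overline{\Om_*}$. Necessarily $u(p_*)=u_*$ and $|a_*-3|\le\ell$, whence $0.9\le t_*\le1.2$. The field $D$ is $C^1$ on $\overline{\Om_*}$. Let $\gamma$ be its integral curve ending at $p_*$. Since $Du<0$, it lies in $\Om_*$ for $t<t_*$. Along $\gamma$, Lemma \ref{L31}(3) gives $-2\le D\mu\le-\frac12$. By \eqref{mass},
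\begin{equation}\label{blow}
\mu(\gamma(t))\sim t_*-t,\qquad \rho(\gamma(t))\sim n(\gamma(t))\sim\frac{\ep}{t_*-t}.
\end{equation}

\section{Visibility from infinity}\label{S7}

\subsection{Filling in the interior}

The data are vacuum for $r\ge4$. In $\{0\le t\le2,\ r\ge4+2t\}$ the standard energy estimates for \eqref{red} propagate the weighted norms \eqref{norm} of $h^1=h-\frac Mr\delta$, with bound $C\ep$. Indeed $M/r$ solves the flat wave equation there, and its quadratic terms are $O(\ep^2r^{-4})$.

Together with $\Om_*$, this gives the solution outside $C_{u_*}$ for $t\le2$. At $t=2$ this region is $\{r>\zeta(2,\om)\}$, where $\zeta(2,\cdot)=u_*+2+O(\ep)$ in $C^{s-1}$. It is vacuum, since the dust stays in $\{r\le3.6\}$. There $\mu\ge\frac12$, so Proposition \ref{P61} gives Cartesian bounds up to its boundary.

\begin{lemma}\label{L71}
If $\delta$ is small in terms of $\ep$, then $(g,\p_tg)$ extends from $\{t=2,\ r\ge\zeta\}$ to data on $\mathbb R^3$ satisfying the hypotheses of Theorem \ref{LT}, with $\ep'\les\ep$ and $f=0$ for $r\ge\zeta$.
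\end{lemma}
\begin{proof}
Fix $\ep$, and take any sequence of data converging to $\cI_\ep$. It suffices to prove the assertion for the late terms of a subsequence.

\medskip
\textbf{Part 1. The symmetric limit}

By Proposition \ref{P61}, we may assume that $u_*$ converges and that extensions of $(\Xi,W,z)$ converge in $C^{s-1}$. By \eqref{mutau}, $\mu>0$ in the interior of the limiting domain. So the limit solves \eqref{red} and the eikonal equation with datum $\cI_\ep$. By uniqueness it is spherically symmetric. In particular $\zeta(2,\cdot)$ tends to a constant $r_1$, and we have a symmetric vacuum datum at $t=2$ on $\{r\ge r_1\}$.

Let $\sigma$ be its area radius, and let $\kappa_1,\kappa_2,\kappa_2$ be the eigenvalues of its second fundamental form. In spherical symmetry, with $'=d/d\sigma$, the constraints \eqref{con} with $J=0$ are equivalent to
\begin{equation}\label{MS}
\bar g=\frac{d\sigma^2}{1-2\mathsf m/\sigma+\sigma^2\kappa_2^2}+\sigma^2d\om^2,\qquad \kappa_1=(\sigma\kappa_2)',\qquad \varrho=\frac{2\mathsf m'}{\sigma^2}.
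\end{equation}
In the vacuum exterior $\mathsf m$ is constant. It equals the Schwarzschild mass $M/2>0$ of $\cI_\ep$.

Extend $\sigma-r$ and $\kappa_2$ to $r\le r_1$, with $C^{35}$ norms $O(\ep)$, so that they vanish near $0$. Set $\mathsf m=\frac M2b(r)$ there. Here $b$ is smooth on $[0,r_1]$ with $b'>0$ on $(0,r_1)$, is a multiple of $r^3$ near $0$, and equals $1-(r_1-r)^{21}$ near $r_1$. Then \eqref{MS} defines an extension of size $O(\ep)$ with
\begin{equation}\label{pos}
J=0,\qquad \varrho\gtrsim\ep(r_1-r)^{20}\quad\text{for }r\le r_1 .
\end{equation}

\medskip
\textbf{Part 2. The perturbed extension}

For each term of the sequence, move $\{r=\zeta(2,\om)\}$ to $\{r=r_1\}$ by a compactly supported diffeomorphism which tends to the identity in $C^{35}$. The induced pair $(\bar g,k)$ then differs from the limit by $o(1)$ in $C^{30}(r_1\le r\le6)$. Extend this difference to the ball with norm $o(1)$, and add it to the extension of Part 1. Define $(\varrho,J)$ by \eqref{con}.

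The new pair is $C^{30}$ on each side of $\{r=r_1\}$. Across this sphere only $\bar g_{rr}$ and $k_{rr}$ have jumps, and the first jump is in the $21$st derivative. The constraints contain only one derivative of $k$, and the curvature tensor does not contain $\p_r^2\bar g_{rr}$. Since the exterior is vacuum, $(\varrho,J)$ vanishes on the sphere together with its derivatives of order at most $19$. It is also $o(1)$-close to the pair \eqref{pos} in $C^{20}$ of the closed ball. By Taylor's formula the difference is $o(1)(r_1-r)^{20}$. Hence $\varrho\ge0$ and $|J|\le o(1)\varrho$.

\medskip
\textbf{Part 3. The Vlasov field}

Choose a radial $0\le f_0\in C_0^\infty(\mathbb R^3)$ with $\int\sqrt{1+|p|^2}f_0\,dp=1$. Let $c^{-1}=\int p_1^2f_0\,dp$. In the orthonormal frame obtained from the $\p_i$ by the Gram--Schmidt process, put
\[
f(x,p)=\big(\varrho(x)+c\,J(x)\cdot p\big)f_0(p).
\]
For late terms of the sequence $f\ge0$. Its energy and momentum densities are $\varrho$ and $J$, so the Einstein--Vlasov constraints hold.

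Undo the diffeomorphism, and extend the lapse and shift so that they are $O(\ep)$-close to $1$ and $0$. Determine $\p_tg$ from $k$ and \eqref{gauge}. In the exterior this reproduces the given $\p_tg$. The resulting $(h,\p_th,f)$ is $O(\ep)$ in $C^{19}$ on $\{r\le6\}$, which proves the lemma.
\end{proof}

\subsection{The outgoing cones}

For $t\ge2$ let $g$ be the metric given by Lemma \ref{L71} and Theorem \ref{LT}.

\begin{lemma}\label{L72}
For $u\in\{u_*,4\}$, the hypersurface $C_u$ continues for all $t\ge2$ as a null graph $r=\zeta_u(t,\om)$, with
\[
|\zeta_u-t+M\ln t|\les1,\qquad |\nas\zeta_u|+|\nas^2\zeta_u|\les\ep .
\]
Along each generator, $\om$ changes by $O(\ep)$.
\end{lemma}
\begin{proof}
Let $L=\p_t+\p_r$. As in \cite{LR}, the gauge condition improves the decay of $h^1_{LL}$. Indeed, $\frac Mr\delta$ satisfies the linearization of \eqref{gauge}. Contracting \eqref{gauge} with $L$ therefore writes $\p_r(h^1_{LL})$ as a combination of $Lh^1$, $r^{-1}\nas h^1$ and $h\,\p h$. Here $\nas$ is taken at fixed $(t,r)$. By \eqref{decay}, these terms are $O(\ep r^{-19/10}\langle r-t\rangle^{-1/2})$, and so are their derivatives in $(r,\om)$ up to order two. Integrating from $r=\infty$, we find that $h^1_{LL}$ and two such derivatives are $O(\ep t^{-7/5})$ for $r\ge t-\ln t$.

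The condition that the graph be null and outgoing is thus
\[
\p_t\zeta_u=\sqrt{1+\zeta_u^{-2}|\nas\zeta_u|^2}-\frac M{\zeta_u}+G(t,\zeta_u,\om,\nas\zeta_u).
\]
For $|p|\le1$ and $r\ge t-\ln t$, the function $G(t,r,\om,p)$ and its derivatives in $(r,\om,p)$ up to order two are $O(\ep t^{-7/5})$.

Let $\xi=|\nas\zeta_u|+|\nas^2\zeta_u|$. At $t=2$ it is $O(\ep)$ by Proposition \ref{P61}. As long as $\xi\le1$ and $\zeta_u\ge t-\ln t$, differentiating the equation gives, along characteristics,
\[
\dot\xi\les\ep t^{-7/5}+t^{-2}\xi^2,\qquad |\dot\om|\les\ep t^{-7/5}+t^{-2}\xi .
\]
Hence $\xi\les\ep$, and the equation gives $\zeta_u=u+t-M\ln t+O(\ep)$. Both conditions are improved. So the characteristics never meet, and the solution is global.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $\zeta=\zeta_{u_*}$, and let $\cE$ be the exterior of $C_{u_*}$ in $\{t\ge0\}$. A past causal curve starting in $\cE$ stays in $\cE$ until it reaches $t=0$. In particular $f=0$ in $\cE\cap\{t\ge2\}$. So $g$ is there the smooth vacuum continuation of our solution. Thus $\cE$ is a development of the data on $\{r>u_*\}$, and it embeds in the maximal development.

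Statement (1) follows from Proposition \ref{P61}, the weighted estimates for $t\le2$, and \eqref{decay}. Statement (2) is \eqref{blow}.

\medskip
\textbf{Proof of (3)}

The field $\mathcal X$ is $C^1$ on $\overline{\Om_*}$ in the coordinates $y$. Its integral curve from $p_*$ stays on $C_{u_*}$ and reaches $t=2$ at a point $q_*$. Let $\Lambda$ be the generator of $C_{u_*}$ starting at $q_*$.

Fix $q\in\Lambda$ and $t<t_*$, and let $q'\in\cE$ be close to $q$. The past null geodesic from $q'$, with direction close to that of $\Lambda$, passes through a point of $\Om_*$ close to $q_*$. From there, follow $\mathcal X$ backwards to $\{a=a_*\}$. We arrive at a point $p'\in\Om_*$ close to $p_*$. Since $|v|=O(\ell)$, the Cartesian segment from $p'$ back to $\gamma(t)$ has speed below $\frac12$. It is therefore timelike and lies in $\cE$. Thus all points of $\cE$ close enough to $q$ lie in the future of $\gamma(t)$.

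It follows that a future causal curve in $\cE$ tending to $q$ has all of $\gamma$ in its past. Suppose it had an endpoint $\hat q$ in the maximal development. Then $\gamma\subset J^+(\gamma(0))\cap J^-(\hat q)$, and this set is compact by global hyperbolicity. So $\Scal$ would be bounded on $\gamma$, contrary to \eqref{blow}. The other assertions in (3) follow from Theorem \ref{LT} and Lemma \ref{L72}.

\medskip
\textbf{Proof of (4)}

Consider the ingoing normal null geodesic from $(0,r_0\om_0)$, and let $r_0\to\infty$. For large $r$ in $\cE$, the Christoffel symbols are $O(r^{-19/20}\langle r-t\rangle^{-1/2})$. As long as the tangent stays near $(1,-\om_0)$, their integral along the geodesic is $O(r_0^{-9/20})$. By continuity, the affinely normalized tangent is $(1,-\om_0)+o(1)$ until the geodesic meets $C_{u_*}$. It does so transversally, at time $(\frac12+o(1))r_0$ and angle $\om_0+o(1)$.

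Assign to $\om_0$ the angle at $t=2$ of the generator which is met. This is a continuous map of $\mathbb S^2$. By Lemma \ref{L72} it moves points by $O(\ep)+o(1)$, so it has degree one and is onto. Hence one of these geodesics ends on $\Lambda$. By (3), it cannot be extended in the maximal development. Since $|\zeta_4-\zeta_{u_*}|\les1$, its affine length after crossing $C_4$ is bounded independently of $r_0$. \qed

\appendix
\section{The existence of the initial data}\label{A}

Let $\varrho_0\ge0$ be smooth, radial, and positive exactly for $r<7/2$. Put
\[
\psi=1+\ep(-\Delta)^{-1}\varrho_0,\qquad \bar g=\psi^4\delta,\qquad k=\kappa(r)\,\psi^4dr^2,\qquad \sigma=\psi^2r .
\]
Since $k$ has rank at most one, $|k|^2=(\mathrm{tr}\,k)^2$. The constraints \eqref{con} become
\[
\varrho=4\ep\psi^{-5}\varrho_0,\qquad J=2\kappa\,\frac{d\sigma}{\sigma}.
\]
They are satisfied by
\[
v_0=\bar v\p_r,\qquad \rho_0=(1-\psi^4\bar v^2)\varrho,\qquad \kappa=\frac{\varrho\,\psi^4\bar v\,\sigma}{2\p_r\sigma}.
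\]
This defines $\cI_\ep$. For $r\ge7/2$ it is the time-symmetric Schwarzschild datum with $M=\frac\ep\pi\int\varrho_0\,dx>0$.

Every neighborhood of $\cI_\ep$ contains data without symmetry. For example, change $(\bar g,k)$ by arbitrary small tensors supported in a compact subset of $\{r<7/2\}$. Since $\varrho>0$ there, \eqref{con} determines a new pair $(\rho_0,v_0)$ close to the old one. Theorem \ref{main} also allows perturbations of noncompact support.

\end{document}
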